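# Polylogarithmic Competitiveness for Online Minimum Linear Arrangement

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dynamic minimum linear arrangement, $n$ items are kept in a list. A request for two items costs their distance, and swapping two neighbours costs 1. The best known online competitive ratio was the trivial $O(n)$, against a randomized lower bound of $\Omega(\log n)$. We prove that the randomized competitive ratio is $O(\log^{10}n)$, and that the same bound holds for itinerant list update. The method also gives polylogarithmic ratios, on arbitrary request sequences, for online bisection with augmentation $1+\varepsilon$ and for online balanced partitioning with augmentation $2+\varepsilon$. The main tool is a low-diameter decomposition of a randomly evolving metric. Up to an additive term, its total recourse is controlled by the drift of the metric alone, however much the metric fluctuates.

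## 1. Introduction

A randomized online algorithm is *$c$-competitive* if $\mathbb E\,\mathrm{ALG}(\sigma)\le c\cdot\mathrm{OPT}(\sigma)+b$ for every request sequence $\sigma$, with $b$ independent of $\sigma$. The adversary is oblivious, and OPT is the dynamic offline optimum.

Throughout, $V$ is a set of $n\ge3$ items and $\lambda=\ln n$. We write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$.

### Problems and previous results

**Dynamic minimum linear arrangement (DMLA).** The algorithm maintains a bijection $\pi:V\to[n]$. On request $(u_t,v_t)$ it may swap adjacent items, at cost 1 per swap. It then pays $|\pi(u_t)-\pi(v_t)|$.

**Itinerant list update (ILU).** A list has a pointer, which must visit each requested item and need not return to the front. Moving the pointer one position costs 1, as does swapping the item under it with a neighbour.

Olver, Pruhs, Schewior, Sitters and Stougie [1] introduced both problems. They gave an offline $O(\log^2n)$-approximation and an $\Omega(\log n)$ lower bound for randomized online algorithms. Bienkowski and Even [2] improved the offline ratio to $O(\log n\log\log n)$. Dallot, Pacut, Bienkowski, Melnyk and Schmid [3] obtained an $O(\log n)$ ratio in a learning variant restricted to disjoint cliques or disjoint paths. As they record, the only general online upper bound was $O(n)$, achieved by never moving.

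**Online balanced partitioning.** Here $n=k\ell$ items are placed on $\ell$ servers. A request costs 1 if its two items are on different servers, and migrating an item costs 1. The optimum has capacity $k$ per server, while an algorithm with augmentation $\alpha$ has capacity $\alpha k$. The case $\ell=2$ is *online bisection*.

For general requests the best known ratios were $O(k\log k)$ with augmentation $2+\varepsilon$ [4] and $O(k\ell\log k)$ with augmentation $1+\varepsilon$ [5]. Deterministic algorithms have ratio $\Omega(k)$ [4], and no better randomized upper bounds were known (see [8]). Polylogarithmic ratios were known for restricted inputs, such as the learning model [6] and ring demands [7, 8].

### New results

**Theorem 1.** DMLA and ILU have randomized online algorithms with
$$\mathbb E\,\mathrm{ALG}\le O(\log^{10}n)\cdot\mathrm{OPT}+O(n^2\log^9n).$$

Together with [1], this shows that the randomized competitive ratio is $(\log n)^{\Theta(1)}$.

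**Theorem 2.** Let $0<\varepsilon\le1$. On arbitrary request sequences, online balanced partitioning has randomized algorithms with ratio

1. $O(\varepsilon^{-2}\log^9n)$ and augmentation $2+\varepsilon$;
2. $O(\ell^2\varepsilon^{-2}\log^9n)$ and augmentation $1+\varepsilon$.

For bisection with fixed $\varepsilon$, this improves $O(n\log n)$ to $O(\log^9n)$.

The algorithms are obtained through the minimax theorem, and we make no claim about running time. Both theorems also hold if requests must be served before moving. That convention at most doubles our cost and does not decrease OPT.

### Approach and credit

Our method resembles the scheme of Räcke, Schmid and Zabrodin [9]. They maintain, online, a packing of paths in the *time-expanded graph*, which has one layer per time step and a migration edge between consecutive copies of each item. The packing certifies a lower bound on OPT. They recluster only as much as this certificate pays for, and they treat the placement of clusters as a separate task. Their reclustering cost is quadratic in the certificate, which leads to ratio $O(\sqrt k)$ on their restricted inputs.

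Our reclustering cost is nearly linear in a fractional certificate. Against a known input distribution, we give the time-expanded graph lengths equal to the conditional expectations of the optimum's lengths. At each scale, a doubly stochastic matrix packs the 4-cycles between consecutive layers, with congestion 2 on migration edges. The changes of this matrix certify the optimum's movement (Lemma 6).

Conditional expectations fluctuate, and following them directly can be expensive. The main new step, Proposition 9, shows that these fluctuations need not be followed.

Combining minimax with the posterior of the offline optimum is a method developed systematically by Kesselheim, Molinaro, Patton and Singla [10]. Spreading metrics on the time-expanded graph were used offline in [2]. We also use Sinkhorn scaling, a Littlewood–Paley-type decomposition, the Gumbel-softmax form of exponential clocks, and the $\ell_1$-contractivity of total-variation denoising. We prove the facts we need about each of these.

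## 2. A clustering theorem and its consequences

An *$\ell_1$-metric* is a nonnegative combination of cut pseudometrics; distances may be zero.

An *evolving metric* is a sequence $d_0,\dots,d_T$ of $\ell_1$-metrics on $V$, adapted to a filtration $(\mathcal F_t)$ on a finite probability space. It has *drift at most $M$* if there are $\mathcal F_{t-1}$-measurable numbers $m_t(v)\ge0$ with
$$\big|\mathbb E[d_t(u,v)\mid\mathcal F_{t-1}]-d_{t-1}(u,v)\big|\le m_t(u)+m_t(v),\qquad \mathbb E\sum_{t,v}m_t(v)\le M.\tag{1}$$
In the time-expanded graph, $d_t$ gives the lengths within layer $t$, and $m_t(v)$ is the length of a migration edge.

Call a partition of $V$ *$D$-small* if, for some time $t$ and some outcome $\omega$, all its parts have diameter at most $D$ in $d_t(\omega)$. This is a fixed family of partitions, and it is closed under refinement.

**Theorem 3.** Let $(d_t)$ have drift at most $M$, and let $D>0$. There are labelings $c_t:V\to\mathbb N$, each determined by the information in $\mathcal F_t$ and an independent random seed, such that:

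* **(a)** almost surely, the label classes of $c_t$ form a $D$-small partition;
* **(b)** for every outcome, $\Pr_{\rm seed}[c_t(u)\ne c_t(v)]\lesssim\lambda^2d_t(u,v)/D$;
* **(c)** $\mathbb E\sum_t|\{v:c_t(v)\ne c_{t-1}(v)\}|\lesssim\lambda^9(M/D+n)$.

Sections 3–5 prove Theorem 3. We first derive Theorems 1 and 2 from it.

### 2.1 Reduction to a known input distribution

Allow null requests $(v,v)$, which cost nothing. It suffices to find, for every $T$ and every distribution on sequences of length $T$, an online algorithm with $\mathbb E\,\mathrm{ALG}\le c\,\mathbb E\,\mathrm{OPT}+b$, where $c$ and $b$ depend on neither $T$ nor the distribution.

Indeed, fixing a suitable seed makes such an algorithm deterministic. For fixed $T$ there are finitely many sequences and finitely many deterministic algorithms. Apply the minimax theorem to the payoff $\mathrm{ALG}-c\,\mathrm{OPT}$. This gives one randomized algorithm satisfying the bound on every sequence of length $T$ and, by padding, on every shorter sequence.

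Describe this algorithm by the probability of each configuration history given each request history. These are countably many numbers in $[0,1]$, so they converge along a subsequence of $T\to\infty$. The online consistency conditions and the cost bounds are finite linear constraints on these numbers. They therefore hold in the limit.

Now fix a distribution. Let $\mathcal F_t$ be generated by the first $t$ requests, and fix an optimal offline solution for each sequence.

### 2.2 Proof of Theorem 1

Let $\pi_t^*$ be the permutation in which the optimum serves request $t$. Put
$$d_t(u,v)=\mathbb E\big[|\pi^*_t(u)-\pi^*_t(v)|\bigm|\mathcal F_t\big],\qquad m_t(v)=\mathbb E\big[|\pi^*_t(v)-\pi^*_{t-1}(v)|\bigm|\mathcal F_{t-1}\big].$$
Then (1) holds with $M=2\,\mathbb E\,\mathrm{OPT}$. Since request $t$ is $\mathcal F_t$-measurable, $\mathbb E\sum_td_t(u_t,v_t)\le\mathbb E\,\mathrm{OPT}$. Also $d_t(u,v)\ge1$ for $u\neq v$.

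For $v\in S\subseteq V$, every permutation satisfies $\sum_{u\in S}|\pi(u)-\pi(v)|\ge|S|(|S|-1)/4$. Hence every $d_t$ satisfies the same inequality, and every part of a $D$-small partition with $D\ge1$ has at most $4D$ items.

Apply Theorem 3 with $D=2^i$ for $i=0,\dots,L=\lceil\log_2n\rceil$, obtaining labelings $c^i_t$. At time $t$, order the items lexicographically by $(c_t^L,\dots,c_t^0)$, breaking ties in a fixed order. Items that agree on all levels above $i$ form an interval of size at most $8\cdot2^i$. This also holds for $i=L$.

*Service.* If $i$ is the highest level at which $u\ne v$ differ, their distance is at most $8\cdot2^i$. If they never differ, it is at most 4. By (b), their expected distance is $\lesssim\lambda^3d_t(u,v)$.

*Movement.* The cost of a step is the number of pairs whose order is reversed. For such a pair, let $i$ be the highest level at which its items differ at either of the two times. One of the two items changed its level-$i$ label, and the other agrees with it on all higher levels. Thus each level-$i$ label change accounts for at most $8\cdot2^i$ pairs. By (c), the expected movement cost, including the initial rearrangement, is
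$$\lesssim n^2+\sum_{i=0}^L2^i\lambda^9(M/2^i+n)\lesssim\lambda^{10}M+\lambda^9n^2.$$
This proves the result for DMLA.

*ILU.* The relation between the two problems is due to [1]; we include an online reduction. Let $v_0$ be the item initially under the pointer. For ILU requests $v_1,v_2,\dots$, simulate the DMLA algorithm on the requests $(v_{t-1},v_t)$, and call its permutations $\pi_t$.

Suppose an ILU solution uses $q$ operations between visiting $v_{t-1}$ and $v_t$. It then makes at most $q$ swaps, and it ends with these two items at distance at most $2q$. Hence $\mathrm{OPT}_{\rm DMLA}\le3\,\mathrm{OPT}_{\rm ILU}$.

To serve $v_t$, insertion-sort the segment of the real list between $v_{t-1}$ and $v_t$, inclusive, into the order $\pi_t$. Then move the pointer to $v_t$. If the two items were at distance $p$ and the sort makes $s$ swaps, this takes $O(p+s)$ operations.

After sorting, their distance is at most their distance in $\pi_t$, so $p\le|\pi_t(v_{t-1})-\pi_t(v_t)|+s$. Each swap removes one inversion between the real and simulated lists. So the total number of real swaps is at most the number of simulated swaps, and the real cost is $O(1)$ times the simulated cost. ∎

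### 2.3 Proof of Theorem 2

Let $d_t(u,v)$ be the probability, given $\mathcal F_t$, that the optimum separates $u$ and $v$ at time $t$. Let $m_t(v)$ be the probability, given $\mathcal F_{t-1}$, that it migrates $v$ at time $t$. Then (1) holds with $M=\mathbb E\,\mathrm{OPT}$.

We apply Theorem 3 and assign labels to servers, initially arbitrarily. Each item follows its label. By (b), the expected communication cost is $\lesssim\lambda^2\,\mathbb E\,\mathrm{OPT}/D$. Let $Z$ be the total number of label changes.

*Part 1.* Take $D=\varepsilon/3$. Every $d_t$ satisfies $\sum_u(1-d_t(u,v))\le k$. So every label class has size at most $k/(1-D)\le(1+\varepsilon/2)k$.

We rebalance as in [7, 9]. While some server has load above $(2+\varepsilon)k$, move one of its nonempty classes $S$ to a server of load at most $k$. Consider the potential
$$\sum_{\text{servers}}\big(\text{load}-(2+\varepsilon/2)k\big)_+.$$
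The move lowers it by at least $\min(|S|,\varepsilon k/2)\ge\varepsilon|S|/3$. A label change raises it by at most 1. Hence the migration cost is $\lesssim(n+Z)/\varepsilon$.

*Part 2.* Take $D=\varepsilon/(2\ell)$. We claim that every $D$-small partition can be packed with loads at most $(1+\varepsilon/2)k$.

The metric witnessing smallness is an average over balanced placements. Choose a representative in each class. On average, at most $Dn=\varepsilon k/2$ items are separated from their representatives. Choose a placement attaining this bound, and put each class on its representative's server. This proves the claim.

Repack initially, and whenever a load exceeds $(1+\varepsilon)k$. Each repacking costs at most $n$, and consecutive repackings are separated by at least $\varepsilon k/2$ label changes. Hence the migration cost is $\lesssim n+\ell Z/\varepsilon$.

In both parts, (c) completes the proof. ∎

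## 3. Kernels of a fixed metric

For an $\ell_1$-metric $d$ and a scale $r>0$, let the *kernel* $P$ be the minimizer, over doubly stochastic matrices, of
$$\Phi(P,d)=\sum_{u,v}P(u,v)\big(d(u,v)/r+\ln P(u,v)\big).$$
The minimum value $\phi(d)$ lies in $[-n\lambda,0]$.

**Lemma 4.** The kernel is unique, entrywise positive and continuous in $d$. It has the form $P(u,v)=e^{\alpha_u+\alpha_v-d(u,v)/r}$. Moreover:

1. $P(u,v)\le e^{-d(u,v)/r}$.
2. $|\ln P(u,w)-\ln P(v,w)|\le2d(u,v)/r$, and hence $\|P(u,\cdot)-P(v,\cdot)\|_1\le4d(u,v)/r$.
3. $\|(I+P)^{-1}\|_{1\to1}\lesssim\lambda$.

*Proof.* Strict convexity gives uniqueness, hence symmetry and, by compactness, continuity. The entries are positive because $p\ln p$ has derivative $-\infty$ at 0. Symmetrized Lagrange multipliers give the stated form.

Since $e^{2\alpha_v}=P(v,v)\le1$, we get item 1. From $e^{-\alpha_u}=\sum_we^{\alpha_w-d(u,w)/r}$ we get $|\alpha_u-\alpha_v|\le d(u,v)/r$. This gives item 2, using $|p-q|\le(p+q)|\ln p-\ln q|$.

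If $\delta$ is a cut pseudometric and $c\ge0$, the matrix $(e^{-c\delta(u,v)})$ is positive semidefinite. By the Schur product theorem, so is $P$. Thus $A=(I-P)/2$ has $\|A\|_{2\to2}\le\frac12$ and $\|A\|_{1\to1}\le1$. It follows that $\|A^i\|_{1\to1}\le\min(1,\sqrt n\,2^{-i})$. Now use $(I+P)^{-1}=\frac12\sum_{i\ge0}A^i$. ∎

Fix the parameters
$$K=900\lambda^2,\qquad r_j=K^j,\qquad J=\min\{j:K^j\ge Kn\},\qquad R=r_J.$$
Then $2\le J\lesssim\lambda$, $R\ge900n$ and $\ln(nR)\le18\lambda$.

Let $P_0=I$, and for $1\le j\le J$ let $P_j$ be the kernel at scale $r_j$. Put $G=\sum_{j=0}^Jr_jP_j^2\succeq I$. For $f\in\mathbb R^V$ define
$$N(f)=f^{\top}G^{-1}f=\min\Big\{\sum_{j=0}^J\frac{\|e_j\|_2^2}{r_j}\ :\ f=\sum_{j=0}^JP_je_j\Big\}.\tag{2}$$
This is the usual least-norm formula. The minimum is attained at $e_j=r_jP_jG^{-1}f$.

For a scalar- or vector-valued function $f$ on $V$, write $\nabla f(u,v)=f(u)-f(v)$, and let $|\cdot|$ denote the Euclidean norm. For $j\ge1$ define, entrywise,
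$$a_j=\sqrt{P_j},\qquad W_j=(a_j-\theta)_+^2,\qquad\text{where }\theta=(nR)^{-1/2}.$$
Define the energies
$$\mathcal E_j(f)=\sum_{u,v}P_j(u,v)|\nabla f(u,v)|^2,\qquad \mathcal W_j(f)=\sum_{u,v}W_j(u,v)|\nabla f(u,v)|^2.$$
Note that $W_j\le P_j$. By Lemma 4(1), $W_j(u,v)>0$ implies $d(u,v)\le18\lambda r_j$.

**Lemma 5.** $\displaystyle N(f)\lesssim\lambda^2\Big(\frac{\|f\|_2^2}R+\sum_{j=1}^J\frac{\mathcal W_j(f)}{r_j}\Big)$.

*Proof.* We first show that, for $1\le j<i\le J$ and every $h$,
$$\mathcal E_j(P_ih)^{1/2}\le14\lambda\,(r_j/r_i)\,\mathcal E_i(h)^{1/2}.\tag{3}$$
We have $\nabla(P_ih)(u,v)=\sum_w(P_i(u,w)-P_i(v,w))(h(w)-h(v))$. By Lemma 4(2) and Cauchy–Schwarz,
$$|\nabla(P_ih)(u,v)|^2\le\big(e^{2d(u,v)/r_i}-1\big)^2\sum_wP_i(v,w)(h(w)-h(v))^2.$$
Fix $v$ and draw $u$ from $P_j(v,\cdot)$. By Lemma 4(1), $\Pr[d(u,v)/r_j>\lambda+\tau]\le e^{-\tau}$. Put $q=r_j/r_i\le1/(8\lambda)$. The expectation of the first factor is then at most
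$$4q^2\int_0^\infty(\lambda+\tau)^2e^{4q(\lambda+\tau)-\tau}\,d\tau\le4q^2\sqrt e\,(2\lambda^2+8\lambda+16)\le(14\lambda q)^2.$$
Summing over $v$ gives (3).

Now set $f_J=f$ and $f_{j-1}=(I-P_j)f_j$. Then
$$f=\sum_{j=0}^JP_jf_j,\qquad f_j=f-\sum_{i>j}P_if_i.$$
For $j\ge1$ let $s_j=(\mathcal E_j(f_j)/r_j)^{1/2}$ and $p_j=(\mathcal E_j(f)/r_j)^{1/2}$. By (3),
$$s_j\le p_j+14\lambda\sum_{i>j}K^{-(i-j)/2}s_i.$$
Since $14\lambda/(30\lambda-1)<\frac12$, Young's convolution inequality gives $\|s\|_2\le2\|p\|_2$. By Jensen's inequality, $\|f_{j-1}\|_2^2\le\mathcal E_j(f_j)$. Hence (2) yields
$$N(f)\le\|f\|_2^2/R+4K\sum_{j\ge1}\mathcal E_j(f)/r_j.$$
Finally, $P_j\le2W_j+2\theta^2$ gives $\mathcal E_j(f)\le2\mathcal W_j(f)+4\|f\|_2^2/R$, and $\sum_{j\ge1}1/r_j\le1$. ∎

## 4. Tracking a Lipschitz function with little movement

In this section $(d_t)$ is an evolving metric with drift at most $M$, so the objects of Section 3 depend on time.

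Within a step $t-1\to t$, unprimed symbols refer to time $t-1$ and primed symbols to time $t$. We write
$$\Delta A=A'-A,\qquad \bar{\mathbb E}=\mathbb E[\,\cdot\mid\mathcal F_{t-1}],\qquad \mathbb S[A]=\mathbb E\sum_{t=1}^TA_t,\qquad B=M+nR\lambda.$$
A quantity is *predictable* if it is $\mathcal F_{t-1}$-measurable. Sums without indices range over ordered pairs of items.

We assume the following *small-step condition*, which Section 5 will arrange:
$$d_t(u,v)\ge1\ \ (u\ne v),\qquad|\Delta d|\le1,\qquad|\Delta\ln P_j|\le1\ \ (1\le j\le J),\quad\text{entrywise.}\tag{4}$$

### 4.1 The certificate

Let $X_j=\Delta\ln P_j$, entrywise. Define the *activity* at scale $j$ by
$$H_j=\sum P_j\big(|\bar{\mathbb E}X_j|+\bar{\mathbb E}X_j^2\big).$$
We have $\Delta P_j=P_j(e^{X_j}-1)$ and $\Delta a_j=a_j(e^{X_j/2}-1)$. So Taylor's formula and (4) give
$$\sum|\bar{\mathbb E}\Delta P_j|+\sum a_j|\bar{\mathbb E}\Delta a_j|+\bar{\mathbb E}\sum(\Delta a_j)^2\lesssim H_j.\tag{5}$$
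Also $\Delta P_j=(a_j+a_j')\Delta a_j$ entrywise, and the rows of $a_j$ and $a_j'$ are unit vectors. Thus, for every $g\in\mathbb R^V$,
$$\|\Delta P_j\,g\|_2^2\le4\|g\|_\infty^2\sum(\Delta a_j)^2.\tag{6}$$

**Lemma 6.** $\mathbb S[H_j]\lesssim\lambda B/r_j$ for $1\le j\le J$.

*Proof.* Drop the index $j$. Since both $P$ and $P'$ are stochastic,
$$\kappa(u):=-\sum_vP(u,v)X(u,v)=\sum_vP(u,v)\big(e^{X}-1-X\big)(u,v)\ge\tfrac13\sum_vP(u,v)X(u,v)^2.$$
Substitute $d'(u,v)/r=\alpha'_u+\alpha'_v-\ln P'(u,v)$ into $\Phi$. This gives $\Phi(P,d')-\phi(d')=\|\kappa\|_1$, and therefore
$$\|\kappa\|_1=\phi(d)-\phi(d')+\frac1r\sum P\,\Delta d.$$
Because $P$ is doubly stochastic, (1) gives the packing inequality $\sum P|\bar{\mathbb E}\Delta d|\le2\|m_t\|_1$. Telescoping,
$$\mathbb S\big[\|\kappa\|_1\big]\le n\lambda+2M/r\le2B/r.\tag{7}$$
This bounds the quadratic part of $H$.

For the linear part, $X(u,v)=\Delta\alpha_u+\Delta\alpha_v-\Delta d(u,v)/r$. Averaging over row $u$ of $P$ gives
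$$\big((I+P)\Delta\alpha\big)(u)=-\kappa(u)+\frac1r\sum_vP(u,v)\Delta d(u,v).$$
Apply $\bar{\mathbb E}$ and Lemma 4(3) to obtain $\|\bar{\mathbb E}\Delta\alpha\|_1\lesssim\lambda(\bar{\mathbb E}\|\kappa\|_1+\|m_t\|_1/r)$. Since $\sum P|\bar{\mathbb E}X|\le2\|\bar{\mathbb E}\Delta\alpha\|_1+2\|m_t\|_1/r$, the lemma follows from (7). ∎

### 4.2 Quadratic variation

**Lemma 7.** Let $z_t$ be an adapted function from $V$ to a Euclidean space, with $|\nabla z_t|\le4d_t$. For $1\le j\le J$,
$$\mathbb S\big[\mathcal W_j'(\Delta z)\big]\lesssim\lambda^3r_jB+\mathbb S[\Gamma],\qquad\text{where }\ \Gamma=\sum_{u,v}W_j(u,v)\,\big|\langle\nabla z(u,v),\bar{\mathbb E}\Delta z(v)\rangle\big|.$$

*Proof.* Drop the index $j$. Expanding the square gives
$$\mathcal W'(z')-\mathcal W(z)=\mathcal W'(\Delta z)+2\sum W\langle\nabla z,\nabla\Delta z\rangle+2\sum\Delta W\langle\nabla z,\nabla\Delta z\rangle+\sum\Delta W|\nabla z|^2.$$
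By (4), all sums can be restricted to the predictable set of pairs with $d\le19\lambda r$. On these pairs $|\nabla z|,|\nabla\Delta z|\lesssim\lambda r$. We bound the last three terms in order.

By the symmetry of $W$, the first has conditional expectation of absolute value at most $4\Gamma$.

For the second, use $|\Delta W|\le2\sqrt{W'}\,|\Delta a|+(\Delta a)^2$. By the AM–GM inequality, the term has absolute value at most
$$\tfrac12\mathcal W'(\Delta z)+O(\lambda^2r^2)\sum(\Delta a)^2.$$

For the third, the function $a\mapsto(a-\theta)_+^2$ has a 2-Lipschitz derivative. Hence $|\bar{\mathbb E}\Delta W|\le2a|\bar{\mathbb E}\Delta a|+\bar{\mathbb E}(\Delta a)^2$. By (5), the term has conditional expectation of absolute value $\lesssim\lambda^2r^2H$.

At all times $0\le\mathcal W(z)\lesssim n\lambda^2r^2$. Telescoping therefore gives
$$\mathbb S[\mathcal W'(\Delta z)]\lesssim\lambda^2r^2\big(n+\mathbb S[H]\big)+\mathbb S[\Gamma].$$
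Now apply Lemma 6 and $nr\le B$. ∎

For the rest of this section, let $y_t:V\to[-R,R]$ be adapted with $|\nabla y_t|\le4d_t$, and put
$$Y=\mathbb S\big[\|\bar{\mathbb E}\Delta y\|_1\big].$$

**Lemma 8.**

1. $\mathbb S[N'(\Delta y)]\lesssim\lambda^6B+\lambda^4Y$.
2. Let $1\le i\le J$. If at each step $e\in\mathbb R^V$ satisfies $\|e\|_\infty\le r_i$, then $\mathbb S[N'(\Delta P_i\,e)]\lesssim\lambda^6B$. The vector $e$ may vary from step to step.

*Proof.* (1) Telescoping $\|y\|_2^2$ gives $\mathbb S[\|\Delta y\|_2^2]\le nR^2+2RY$. Apply Lemma 7 with $z=y$. Here $\Gamma\lesssim\lambda r_j\|\bar{\mathbb E}\Delta y\|_1$, so
$$\mathbb S[\mathcal W_j'(\Delta y)]/r_j\lesssim\lambda^3B+\lambda Y.$$
Sum over the $J\lesssim\lambda$ scales and use Lemma 5.

(2) Let $f=\Delta P_i\,e$. By (5), (6) and Lemma 6, $\mathbb S[\|f\|_2^2]\lesssim r_i\lambda B$. Since $\mathcal W'_j(f)\le4\|f\|_2^2$, it follows that
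$$\mathbb S\Big[\|f\|_2^2/R+\sum_{j\ge i}\mathcal W_j'(f)/r_j\Big]\lesssim\lambda B.$$
By Lemma 5, it remains to show that $\mathbb S[\mathcal W_j'(f)]\lesssim\lambda^3r_jB$ for $j<i$.

Define $z(v)=r_i\,a_i(v,\cdot)\in\mathbb R^V$. Lemma 4(2) gives
$$r_i|a_i(u,w)-a_i(v,w)|\le d(u,v)\max\{a_i(u,w),a_i(v,w)\},$$
so $|\nabla z|\le\sqrt2\,d$. If $W_j(u,v)>0$, then $d(u,v)\le18\lambda r_j\le r_i$, and the right side above is $\lesssim\lambda r_j\,a_i(v,w)$. Hence, in Lemma 7,
$$\Gamma\lesssim\lambda r_jr_i\sum a_i|\bar{\mathbb E}\Delta a_i|\lesssim\lambda r_jr_iH_i.$$
Lemmas 6 and 7 now give $\mathbb S[\mathcal W_j'(\Delta z)]\lesssim\lambda^3r_jB$.

Put $A=a_i+a_i'$. Then
$$\Delta P_i(u,w)-\Delta P_i(v,w)=A(u,w)\big(\Delta a_i(u,w)-\Delta a_i(v,w)\big)+\big(A(u,w)-A(v,w)\big)\Delta a_i(v,w).$$
If $W_j'(u,v)>0$, then $d(u,v),d'(u,v)\lesssim\lambda r_j$. For such pairs, Cauchy–Schwarz gives
$$|\nabla f(u,v)|\lesssim|\nabla\Delta z(u,v)|+\lambda r_j|\Delta a_i(v,\cdot)|.$$
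Therefore
$$\mathbb S[\mathcal W_j'(f)]\lesssim\mathbb S[\mathcal W_j'(\Delta z)]+\lambda^2r_j^2\,\mathbb S[H_i]\lesssim\lambda^3r_jB.\qquad∎$$

### 4.3 The tracker

**Proposition 9.** There are adapted functions $x_t:V\to\mathbb R$ with
$$\|x_t-y_t\|_\infty\le R/100,\qquad|\nabla x_t|\le5d_t,\qquad\mathbb S\big[\|\Delta x\|_1\big]\lesssim\lambda^7B+\lambda^5Y.$$

*Proof.* Let $\mu=1/(100(J+1))$. Set $x_0=y_0$ and
$$x_t=\arg\min_{w\in\mathbb R^V}\big\{2\mu\|w-x_{t-1}\|_1+N_t(w-y_t)\big\}.$$

*Accuracy and Lipschitz bound.* The optimality condition shows that $g=G^{-1}(x-y)$ satisfies $\|g\|_\infty\le\mu$ at all times. Thus
$$x-y=\sum_{j=0}^JP_je_j,\qquad e_j=r_jP_jg,\qquad\|e_j\|_\infty\le\mu r_j.$$
This gives $\|x-y\|_\infty\le2\mu R\le R/100$. Each $P_je_j$ is $4\mu$-Lipschitz, by Lemma 4(2) for $j\ge1$ and by (4) for $j=0$. So $x$ is 5-Lipschitz.

*Movement.* Comparing $x'$ with the candidate $w=x$ gives
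$$2\mu\|\Delta x\|_1+N'(x'-y')\le N'(x-y').\tag{8}$$
Let $f=\Delta y+\sum_{j\ge1}\Delta P_j\,e_j$, and let $f=\sum_{j\ge0}P_j'f_j$ be its optimal representation in (2). Then $x-y'=\sum_jP_j'(e_j-f_j)$. By (2),
$$N'(x-y')\le\sum_j\frac{\|e_j-f_j\|_2^2}{r_j}=N(x-y)-2\sum_j\langle P_jg,f_j\rangle+N'(f).$$
Since the kernels are symmetric,
$$\sum_j\langle P_jg,f_j\rangle=\langle g,f\rangle-\sum_j\langle\Delta P_jg,f_j\rangle.$$
Also $2\langle\Delta P_jg,f_j\rangle\le r_j\|\Delta P_jg\|_2^2+\|f_j\|_2^2/r_j$. Hence
$$N'(x-y')\le N(x-y)-2\langle g,f\rangle+2N'(f)+\sum_{j\ge1}r_j\|\Delta P_jg\|_2^2.$$
Insert this into (8) and telescope. The potential $N(x-y)$ is nonnegative and initially zero, and $g$ is predictable. We obtain
$$2\mu\,\mathbb S\big[\|\Delta x\|_1\big]\le2\mu\,\mathbb S\big[\|\bar{\mathbb E}f\|_1\big]+2\,\mathbb S[N'(f)]+\sum_{j\ge1}r_j\,\mathbb S\big[\|\Delta P_jg\|_2^2\big].$$
We bound the three terms using $\mu J\le1$.

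* The $e_j$ are predictable, so (5) and Lemma 6 give $\mathbb S[\|\bar{\mathbb E}f\|_1]\lesssim Y+\lambda B$.
* We have $N'(f)\le2N'(\Delta y)+2J\mu^2\sum_{j\ge1}N'(\Delta P_j\,e_j/\mu)$. So Lemma 8 gives $\mathbb S[N'(f)]\lesssim\lambda^6B+\lambda^4Y$.
* By (5), (6) and Lemma 6, the last term is $\lesssim\mu^2J\lambda B\le\lambda B$.

Divide by $2\mu$ and use $1/\mu\lesssim\lambda$. ∎

## 5. Proof of Theorem 3

### Step 1: Rescale and make the steps small

Put
$$\delta_t=\frac{20R\lambda}{D}\,d_t,\qquad\hat d_t(u,v)=\delta_t(u,v)+\mathbf 1[u\ne v].$$
This is an evolving metric with drift at most $20R\lambda M/D$.

On the convex hull of its finitely many values, each $\ln P_j$ is uniformly continuous. Hence there is $\eta>0$ such that (4) holds for any process in this hull whose steps have sup-norm at most $\eta$.

We obtain such a process by subdividing each step $t-1\to t$. Let $\mathsf I$ be the realized atom of $\mathcal F_t$.

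1. Move linearly from $\hat d_{t-1}$ to $\mathbb E[\hat d_t\mid\mathcal F_{t-1}]$ in many equal steps. Divide the original drift equally among them.
2. Reveal $\nu$ signals, independent given $\mathsf I$. Each equals $\mathsf I$ with probability $\gamma$, and is otherwise a uniformly random atom of $\mathcal F_t$. After each signal, let the metric be the conditional expectation of $\hat d_t$. These steps have no drift. By Bayes' rule, they all have size at most $\eta$ if $\gamma>0$ is small enough.
3. Reveal $\mathsf I$ without changing the metric. Then move linearly to $\hat d_t$ in many equal, predictable steps.

The expected drift added in the third stage is at most $n$ times the expected sup-norm distance remaining after the second. For fixed $\gamma$ this tends to 0 as $\nu\to\infty$, because the signal frequencies identify $\mathsf I$. Choose $\nu$ to make it at most $1/T$.

The subdivided process lives on a finite probability space and satisfies (4). Up to original time $t$, it can be generated from $\mathcal F_t$ and independent noise, which we include in the seed. Section 4 applies to it, with
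$$B\le20R\lambda M/D+1+nR\lambda\lesssim R\lambda\,(M/D+n).\tag{9}$$

### Step 2: A random function that separates far pairs

Write $P=P_J$ for the kernel of $\hat d$ at scale $R$. For each $w\in V$, draw independently $\zeta_w\sim\mathrm{Exp}(1)$ and a uniform sign $\xi_w$. These stay fixed over time. Define
$$Q(v,w)=\frac{(P(v,w)/\zeta_w)^2}{\sum_{w'}(P(v,w')/\zeta_{w'})^2},\qquad y(v)=R\sum_w\xi_wQ(v,w).$$

**Lemma 10.** We always have $|y|\le R$ and $|\nabla y|\le4\hat d$. Moreover $\mathbb E_{\zeta,\xi}Y\lesssim\lambda B$. If $\hat d(u,v)\ge20R\lambda$, then
$$\Pr_{\zeta,\xi}\big[|y(u)-y(v)|\ge R/4\big]\ge1/5.$$

*Proof.* The bound $|y|\le R$ is clear. View $y(v)$ as a function of the vector $\ln P(v,\cdot)$. Its derivative in a direction $h$ is $2R\,\mathrm{Cov}_{Q(v,\cdot)}(\xi,h)$, which has absolute value at most $2R\|h\|_\infty$. Lemma 4(2) now gives the Lipschitz bound.

Next we show that
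$$\mathbb E_\zeta Q(v,w)\le4P(v,w).\tag{10}$$
We may assume $p=P(v,w)\le\frac12$. The clocks $\tau_{w'}=\zeta_{w'}/P(v,w')$ are independent exponentials whose rates sum to 1. Let $\rho=\min_{w'\ne w}\tau_{w'}/\tau_w$. Then $Q(v,w)\le\min(1,\rho^2)$ and
$$\Pr[\rho>s]=\frac p{p+(1-p)s}\le\frac{2p}s.$$
Thus $\mathbb EQ(v,w)\le\int_0^12s\cdot(2p/s)\,ds=4p$.

*Drift.* Fix $v$. Write $Q_w=Q(v,w)$, $X_w=X_J(v,w)$ and $\psi=y(v)/R$. Since $|X_w|\le1$,
$$\frac{\Delta y(v)}R=\frac{\sum_wQ_w(\xi_w-\psi)(e^{2X_w}-1)}{\sum_wQ_we^{2X_w}}=2\sum_wQ_w(\xi_w-\psi)X_w+O\Big(\sum_wQ_wX_w^2\Big).$$
For fixed $\zeta$ and $\xi$, it follows that
$$|\bar{\mathbb E}\Delta y(v)|\lesssim R\sum_wQ_w\big(|\bar{\mathbb E}X_w|+\bar{\mathbb E}X_w^2\big).$$
The variables $X_w$ do not depend on $\zeta$ or $\xi$. By (10) and Lemma 6, $\mathbb E_{\zeta,\xi}Y\lesssim R\,\mathbb S[H_J]\lesssim\lambda B$.

*Separation.* Consider the clocks of row $u$. Let $w^*$ have the smallest clock, with value $\tau^*\sim\mathrm{Exp}(1)$. Given $w^*$ and $\tau^*$, every other $\tau_w$ has density at most $P(u,w)$ on $(\tau^*,\infty)$. Hence
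$$\mathbb E\Big[\frac1{Q(u,w^*)}-1\Big]=\mathbb E\sum_{w\ne w^*}(\tau^*/\tau_w)^2\le\mathbb E\,\tau^*=1.$$
So $Q(u,w^*)\ge\frac13$ with probability at least $\frac12$.

Every $w$ is at distance at least $10R\lambda$ from $u$ or from $v$. By Lemma 4(1) and (10),
$$\mathbb E\sum_w\min\{Q(u,w),Q(v,w)\}\le4n^{-9}.$$
This sum therefore exceeds $\frac1{12}$ with probability less than $0.01$.

Thus $Q(u,w^*)-Q(v,w^*)\ge\frac14$ with probability at least $0.49$. In that event, whatever the other signs are, at least one value of $\xi_{w^*}$ gives $|y(u)-y(v)|\ge R/4$. ∎

Apply Proposition 9 for each fixed $\zeta,\xi$, and keep only the original times. We obtain functions $x_t$ with
$$\|x_t-y_t\|_\infty\le R/100,\qquad|\nabla x_t|\le5\delta_t+5,\qquad\mathbb E\sum_t\|x_t-x_{t-1}\|_1\lesssim\lambda^7B.\tag{11}$$

### Step 3: Remove the additive error

For $x\in\mathbb R^V$, let $\bar x$ minimize
$$\tfrac12\|\bar x-x\|_2^2+3\sum_{\{u,v\}}|\bar x(u)-\bar x(v)|.$$
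The optimality condition reads $\bar x(u)=x(u)-3\sum_{w\ne u}s(u,w)$. Here $s$ is antisymmetric, and $s(u,w)$ is a subgradient of the absolute value at $\bar x(u)-\bar x(w)$. This has three consequences.

* $\|\bar x-x\|_\infty\le3n\le R/300$.
* $|\nabla\bar x|\le(|\nabla x|-6)_+$. Indeed, if $\bar x(u)>\bar x(v)$, then $s(u,w)\ge s(v,w)$ for all other $w$, and $s(u,v)-s(v,u)=2$.
* $\|\bar x-\bar z\|_1\le\|x-z\|_1$. To see this, subtract the two optimality conditions and sum over $S=\{u:\bar x(u)>\bar z(u)\}$. Pairs inside $S$ cancel. For $u\in S$ and $w\notin S$, the subgradient for $x$ is at least the one for $z$. Hence $\sum_u(\bar x-\bar z)_+(u)\le\sum_u(x-z)_+(u)$. Add the same inequality with $x$ and $z$ exchanged.

So $\|\bar x_t-y_t\|_\infty\le R/50$ and $|\nabla\bar x_t|\le5\delta_t$. The movement bound in (11) also holds for $\bar x_t$.

### Step 4: Labels

Draw $U$ uniformly from $[0,1)$, once, and give $v$ the label $\lfloor5\bar x_t(v)/R+U\rfloor$. Call the whole construction so far, with its own seed, a *copy*.

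Two real numbers at distance $h$ receive different labels with probability $\min(1,5h/R)$. So a copy has the following properties, the first two for each outcome of the original space.

* It separates $u$ and $v$ with probability at most $25\delta_t(u,v)/R=500\lambda\,d_t(u,v)/D$.
* If $d_t(u,v)>D$, it separates them with probability at least $\frac15$. This follows from Lemma 10 and $R/4-2R/50>R/5$.
* Its expected total number of label changes is $\lesssim\lambda^7B/R\lesssim\lambda^8(M/D+n)$, by (9) and (11).

A *block* consists of $\lceil20\lambda\rceil+1$ independent copies. It labels each item by the tuple of its labels in these copies. A collection of copies is *bad* at time $t$ if the partition defined by its tuples is not $D$-small.

Fix an outcome of the original space. By a union bound over pairs, a block is bad at a given time with probability at most $n^2(4/5)^{20\lambda}\le n^{-2}$. This remains true if any one copy is deleted from the block.

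Take an infinite sequence of independent blocks. Let $b_t$ be the index of the first block that is not bad at time $t$; it is almost surely finite. Let $c_t(v)$ encode $b_t$ together with the tuple of $v$ in block $b_t$. Property (a) holds by construction.

For (b), the first $b-1$ blocks are all bad with probability at most $n^{-2(b-1)}$, independently of block $b$. Therefore
$$\Pr[c_t(u)\ne c_t(v)]\le\sum_{b\ge1}n^{-2(b-1)}\Pr[\text{block }b\text{ separates }u,v]\lesssim\lambda^2d_t(u,v)/D.$$

For (c), fix a step $t-1\to t$. Let $Z_b$ be the number of label changes in this step, summed over the copies of block $b$. For $b=\min(b_{t-1},b_t)$, all earlier blocks are bad at time $t$, and the number of changes of $c$ is at most
$$Z_b+n\cdot\mathbf 1[\text{block }b\text{ is bad at exactly one of the two times}].$$
If the indicator is 1, some copy in the block changed a label. Since refinements of $D$-small partitions are $D$-small, the block without that copy is also bad at one of the two times. For each fixed block and copy, these two events are independent. So for fixed $b$ the indicator has expectation at most $2n^{-2}\,\mathbb EZ_b$.

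The expected number of changes of $c$ in this step is therefore at most
$$\sum_{b\ge1}n^{-2(b-1)}(1+2/n)\,\mathbb EZ_1\le3\,\mathbb EZ_1.$$
Sum over steps and average over outcomes. A block has $O(\lambda)$ copies, so the total is $\lesssim\lambda^9(M/D+n)$. This proves Theorem 3, and with it Theorems 1 and 2. ∎
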